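\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\tits}{\partial_T}
\newcommand{\geo}{\partial_\infty}
\DeclareMathOperator{\Min}{Min}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\begin{document}

\title[The Tits Alternative for 4-manifolds]{The Tits Alternative for non-positively curved 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

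\begin{abstract}
The Tits Alternative predicts that a subgroup of a CAT(0) group is virtually abelian or contains a non-abelian free group. We prove this for the fundamental group of every closed smooth $4$-manifold of non-positive curvature. It is deduced from a result on CAT(0) spaces of arbitrary dimension: the alternative holds if all $3$-flats lie near a locally finite family of flats, no two of which contain parallel planes. Nothing is assumed about the remaining $2$-flats. The proof rests on regular points of the Tits boundary. A counterexample would force branching at infinity along a whole arc next to a periodic geodesic, and we show that periodicity rules this out.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
A {\em CAT(0) group} is a group $\Ga$ which acts {\em geometrically}, that is properly, cocompactly and by isometries, on a proper CAT(0) space $X$. The classical examples are fundamental groups of closed Riemannian manifolds of non-positive curvature. The small subgroups of such groups are well understood: amenable subgroups are virtually abelian \cite{AB}. In analogy with Tits' theorem on linear groups \cite{Tits}, all other subgroups are expected to be large, see \cite[Question~2.8]{Bes} and \cite[Section~5]{Cap}.

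\begin{conj}[Tits Alternative]
Every subgroup of a CAT(0) group is virtually abelian or contains a non-abelian free group.
\end{conj}

The conjecture is open even for closed manifolds. The known cases include:
\begin{itemize}
\item subgroups which contain a rank one isometry \cite{Bal,Ham};
\item cube complexes \cite{SW};
\item spaces with isolated flats \cite{HK};
\item piecewise smooth complexes of dimension two \cite{OP};
\item closed $3$-manifolds, and closed real analytic $4$-manifolds which satisfy an additional condition, the absence of so-called cycles \cite{Xie}.
\end{itemize}
More is known if one only asks for a free subgroup in $\Ga$ itself. This was settled for manifolds in \cite{BE}, and for geodesically complete spaces without $3$-flats in \cite{St3}. Those arguments go through rank rigidity and do not apply to arbitrary subgroups. In general, it was shown only recently that CAT(0) groups have no infinite torsion subgroups \cite{HIJKW}.

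We settle the conjecture for manifolds of dimension four.

\begin{introthm}\label{thm_A}
Let $V$ be a closed smooth Riemannian $4$-manifold of non-positive sectional curvature. Then every subgroup of $\pi_1(V)$ is virtually abelian or contains a non-abelian free group.
\end{introthm}

The bulk of the proof works for singular spaces of any dimension.

\begin{dfn}
Let $\Ga$ act geometrically on a proper CAT(0) space $X$. We say that $X$ has {\em isolated higher flats} if there are a locally finite $\Ga$-invariant family $\F$ of flats of dimension at least $3$ and a constant $D$ such that
\begin{enumerate}
\item every $3$-flat lies in the closed $D$-neighborhood of a member of $\F$;
\item no $2$-flat lies in bounded neighborhoods of two distinct members of $\F$.
\end{enumerate}
\end{dfn}

\begin{introthm}\label{thm_B}
Let $\Ga$ act geometrically on a proper CAT(0) space with isolated higher flats. Then every subgroup of $\Ga$ is virtually abelian or contains a non-abelian free group.
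\end{introthm}

The hypothesis is much weaker than having isolated flats in the sense of \cite{HK}. The $2$-flats may branch and need not be periodic. A member of $\F$ may share lines with other members and with arbitrary $2$-flats. The family $\F$ may also be empty. We do not prove the conjecture in general, and it remains open for manifolds of dimension at least five.

\medskip

Our starting point is an idea of Stadler \cite{St1}. At a periodic flat, branching in the Tits boundary can be pulled back to flat half-spaces, and accumulating half-spaces produce one of higher dimension. Hence most ideal points of a periodic Morse flat are {\em regular}: they have a Tits neighborhood inside the boundary of the flat. The other ideal points of the flat are called {\em singular}. In our setting this leads to the following picture.

\begin{introthm}\label{thm_C}
Let $X$ have isolated higher flats.
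\begin{enumerate}
\item For every $F\in\F$ the sphere $\tits F$ has only finitely many singular points.
\item Every spherical lune in $\tits X$ lies in one of these spheres.
\item If a closed ball of radius less than $\frac\pi4$ in $\tits X$ meets none of these spheres, then all its triangles are tripods.
\end{enumerate}
\end{introthm}

Here is how regular points lead to free subgroups. Suppose that $G<\Ga$ is not amenable and has no non-abelian free subgroup. Let $A\subset\geo X$ be the support of the hitting measure of a random walk on $G$. The failure of ping-pong forces $A$ to contain many points between any two of its points. Together with Theorem~\ref{thm_C}, this implies that every ideal point is an antipode of almost every point of $A$. We then find an arc in $A$ which lies on the boundary of a flat half-plane attached to an axis of some $a\in G$. Tits geodesics must branch off everywhere along this arc.

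If $a$ preserves the half-plane, then a variant of Stadler's argument shows that the arc contains regular points, which is absurd. The main novelty concerns the case where $a$ moves the half-plane, so that no periodicity is available along it. In this case we construct lines with ends in $A$ which cross the axis with slopes tending to zero. The half-planes bounded by these lines accumulate on a $3$-dimensional slab where none can exist.

\subsection{Credits}
Pulling back a slowly diverging ray by a cocompact group goes back to Hruska and Kleiner \cite[Lemma~2.3.1]{HK}. The passage from accumulating half-planes to a higher dimensional half-space, and the use of intersecting parallel sets, are taken from \cite[Section~4]{St1}. Tits distances between closed invariant sets were studied in \cite{GS,Ricks}. Detecting dimension by barycenters is due to Kleiner \cite{Kl}. Section~\ref{sec_four} gives a version, for flats which need not be closed, of the splitting theorem of Leeb and Scott \cite{LS}; see also Schroeder \cite{Sch}.

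\section{Preliminaries}

General references are \cite{Bal,BH}.

\subsection{Metric spaces}
We write $|x,y|$ for distances. Open balls and neighborhoods are denoted by $B_r$ and $N_r$, closed ones by $\bar B_r$ and $\bar N_r$. A {\em line} is a complete geodesic. A triangle is a {\em tripod} if its three sides have a common point. We will use the Knaster--Kuratowski--Mazurkiewicz lemma in the following form: if three closed sets cover a $2$-simplex and each contains a different side, then they have a common point.

\subsection{CAT(1) spaces}
Local geodesics of length at most $\pi$ are geodesics, and geodesics of length less than $\pi$ are determined by their endpoints. We put $\angle=\min(|\cdot,\cdot|,\pi)$. Two points are {\em antipodes} if their angle is $\pi$. A {\em lune} is a subset isometric to the spherical suspension of a non-trivial segment of length less than $\pi$.

Let $\xi_1,\dots,\xi_k$ lie in a closed ball of radius less than $\frac\pi4$, and let $\la_i\ge0$ be weights with sum $1$. The function $\sum\la_i\cos\angle(\cdot,\xi_i)$ has a unique maximum point, the {\em barycenter}. It is the direction of the usual barycenter in the Euclidean cone. Hence it lies in the ball and depends continuously on the weights. It lies on $\xi_i\xi_j$ if all other weights vanish.

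\subsection{CAT(0) spaces}
Let $X$ be a proper CAT(0) space. We write $\geo X$ for its ideal boundary with the cone topology and $\tits X$ for the Tits boundary. Convergence of ideal points refers to the cone topology, in which the Tits metric is lower semicontinuous. A line whose ends have Tits distance $\pi$ bounds a flat half-plane. The parallel set of a $k$-flat $E$ splits as $P(E)=\R^k\times Y$.

The Busemann function $b_\eta$ is convex and $1$-Lipschitz. Along a ray asymptotic to $\xi$, its slope is non-decreasing with limit $-\cos\angle(\xi,\eta)$.

\begin{lem}\label{lem_sum}
Let $\xi^\pm\in\geo X$ and $f=b_{\xi^-}+b_{\xi^+}$.
\begin{enumerate}
\item A point lies on a line from $\xi^-$ to $\xi^+$ if and only if it minimizes $f$. This is the case if it minimizes $b_{\xi^-}$ on a horoball centered at $\xi^+$.
\item If $\angle(\eta,\xi^-)+\angle(\eta,\xi^+)\le\pi$, then $f$ is non-increasing along rays to $\eta$. In particular, $\eta\in\geo P(c)$ for every line $c$ from $\xi^-$ to $\xi^+$.
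\end{enumerate}
\end{lem}

\begin{proof}
Part (2) follows from the slope formula and (1). If $q$ minimizes $f$, then $b_{\xi^-}$ grows at unit speed along $q\xi^+$, so the rays $q\xi^\pm$ form a line. The converse is the triangle inequality.

Suppose that $q$ minimizes $b_{\xi^-}$ on $\{b_{\xi^+}\le0\}$. Let $q'$ be any point and $t=b_{\xi^+}(q')$. Move $q'$ by distance $|t|$, towards $\xi^+$ if $t\ge0$ and towards $\xi^-$ otherwise. The resulting point lies in the horoball, and $b_{\xi^-}$ has changed by at most $+t$. Hence $f(q')\ge b_{\xi^-}(q)\ge f(q)$.
\end{proof}

\begin{lem}\label{lem_escape}
Let $C_n$ be closed convex sets whose nearest points $p_n$ to $o\in X$ converge to $\om\in\geo X$. If $\eta_n\in\geo C_n$ converge to $\eta$, then $\angle(\eta,\om)\le\frac\pi2$.
\end{lem}

\begin{proof}
The projection to $C_n$ is $1$-Lipschitz, so $b_{\eta_n}(p_n)\le b_{\eta_n}(o)$. By convexity, $b_\eta\le b_\eta(o)$ on the ray $o\om$.
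\end{proof}

A flat is {\em periodic} if some group of isometries of $X$ acts geometrically on it. It is {\em Morse} if it bounds no flat half-space.

\begin{thm}[{\cite[Theorems~D and~4.10]{St1}}]\label{thm_stadler}
Let $F\subset X$ be a periodic Morse flat. Then the singular points of $\tits F$ are covered by finitely many round spheres $\si\subset\tits F$. Each of them bounds a round hemisphere $\tau\subset\tits X$ with $\tau\cap\tits F=\si$.
\end{thm}

Since $\si$ bounds a flat, $\tau$ is the ideal boundary of a flat half-space.

\subsection{Geometric actions}
Let $\Ga$ act geometrically on $X$ and fix $o\in X$. We use the following facts.
\begin{itemize}
\item Amenable subgroups of $\Ga$ are virtually abelian \cite[Corollary~B]{AB}, \cite[II.7.5]{BH}.
\item Every infinite subgroup of $\Ga$ contains an element of infinite order \cite[Theorem~1.1]{HIJKW}. Such an element has an axis.
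\item For a finite set $S\subset\Ga$ and $r\ge 0$, the centralizer of $S$ acts cocompactly on the set of points moved at most $r$ by all elements of $S$. This is the usual pigeonhole argument, see \cite{Ru}.
\end{itemize}

\begin{thm}[{$\pi$-convergence, \cite[Lemma~19]{PS}}]\label{thm_pi}
Let $g_n\in\Ga$ satisfy $g_no\to z$ and $g_n^{-1}o\to y$, where $y,z\in\geo X$. Let $0\le\theta<\pi$ and let $K\subset\geo X\setminus\bar B_\theta(y)$ be compact. Then every neighborhood of $\bar B_{\pi-\theta}(z)$ in $\geo X$ contains $g_nK$ for large $n$.
\end{thm}

\section{The Tits boundary of a space with isolated higher flats}\label{sec_boundary}

The aim of this section is to prove Theorem~\ref{thm_C}. In Sections~\ref{sec_boundary}--\ref{sec_axis}, $X$ has isolated higher flats. We refer to the sets $\tits F$, $F\in\F$, as {\em the spheres}. By local finiteness, $\F$ is countable and its members are periodic.

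\subsection{Singular points on the spheres}

\begin{lem}\label{lem_slab}
\begin{enumerate}
\item For every $r$ there is $R(r)$ such that no flat $2$-disc of radius $R(r)$ lies in the closed $r$-neighborhoods of two distinct members of $\F$. In particular, distinct spheres have no arc in common.
\item There is $W>0$ with the following property. If a $2$-flat $E$ has a parallel $2$-flat at distance at least $W$, then $E\subset\bar N_{D+W}(F)$ for some $F\in\F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise we move the centers of larger and larger such discs into a compact set. By local finiteness, a limit is a $2$-flat near two distinct members. A common arc of two spheres would give a flat sector near both members.

(2) Put $R=R(D+1)+1$. By compactness there is $\varrho\ge R$ such that, for every flat $3$-ball of radius $\varrho$, the concentric $R$-ball lies in the closed $(D+1)$-neighborhood of a member. Put $W=2\varrho$. Let $E'$ be the $2$-flat at distance $\varrho$ from $E$ in the slab between $E$ and the given parallel flat. Every $R$-disc in $E'$ lies in $\bar N_{D+1}(F)$ for some $F\in\F$. By (1), $F$ does not depend on the disc.
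\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_C}(1)]
Let $E\times[0,\infty)$ be a flat half-space, where $E$ is parallel to a $2$-flat in $F\in\F$. By Lemma~\ref{lem_slab}, each $E\times\{t\}$ lies in the closed $(D+W)$-neighborhood of a member, which must be $F$. So the ideal boundary of the half-space lies in $\tits F$. It follows that $F$ is Morse, and that all spheres $\si$ in Theorem~\ref{thm_stadler} have dimension $0$.
\end{proof}

\subsection{From triangles at infinity to 3-flats}

\begin{lem}\label{lem_balance}
Let $v_1,\dots,v_k\in\R^2$ be unit vectors with $v_1,v_2$ linearly independent and $\sum m_iv_i=0$, where $m_i>0$. Let $Y$ be a proper CAT(0) space and let $\om:\{-v_1,-v_2,v_1,\dots,v_k\}\to\tits Y$ be a map which does not increase angles. If $y$ minimizes $\sum m_ib_{\om(v_i)}$, then the ray $y\om(v_1)$ lies in a $2$-flat.
\end{lem}

\begin{proof}
Along $y\om(v)$ the slope of $b_{\om(v_i)}$ is at most $-\langle v,v_i\rangle$. The weighted sum of these bounds is zero, so minimality forces equality. Hence for $j=1,2$ the rays $y\om(\pm v_j)$ form a line $\ell_j$, and $\ell_1\ne\ell_2$. By Lemma~\ref{lem_sum}, $\ell_1\subset P(\ell_2)$. So the two lines span a flat.
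\end{proof}

\begin{lem}\label{lem_trap}
Let $\xi_1,\dots,\xi_k$ lie in a ball of radius less than $\frac\pi4$ in $\tits X$. Let $\xi$ be their barycenter for weights $\la_i>0$, and suppose $\eps_i=|\xi,\xi_i|>0$. Put $m_i=\la_i\sin\eps_i$ and let $\theta_{ij}$ be the spherical comparison angle at $\xi$ between $\xi_i$ and $\xi_j$. Assume the following.
\begin{itemize}
\item[$(*)$] Whenever $c\subset X$ is a line with $P(c)=\R\times Y$ and $c=\R\times\{y\}$, and $\om_i\in\geo Y$ are such that $\angle(\om_i,\om_j)\le\theta_{ij}$ and $y$ minimizes $\sum m_ib_{\om_i}$, the ray $y\om_1$ lies in a $2$-flat of $Y$.
\end{itemize}
Then $\xi$ lies in one of the spheres.
\end{lem}

\begin{proof}
Put $\Phi=\sum\la_ib_{\xi_i}$, normalized by $\Phi(o)=0$, and $\mu=\sum\la_i\cos\eps_i>0$. Along every ray to $\xi$, the slope of $\Phi$ is at most $-\mu$. So $\Phi$ has no local minimum. Its minimum on $\bar B_t(o)$ is therefore attained at a unique point $p(t)$, which has distance $t$ from $o$ and depends continuously on $t$.

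The function $h(t)=\Phi(p(t))$ is convex and $h(t)\le-\mu t$. If $\xi'$ is an ideal accumulation point of $p(t)$, then by convexity the slope of $\Phi$ along $o\xi'$ is at most $\lim h(t)/t$. By the definition of the barycenter, $\lim h(t)/t=-\mu$ and $\xi'=\xi$. So $p(t)\to\xi$.

Let $t_n\to\infty$. After passing to a subsequence, we find $\gamma_n\in\Ga$ such that the images of $p(t_n)$, $o$, $\xi$, $\xi_i$ under $\gamma_n$ converge to $\bar p$, $\eta$, $\bar\xi$, $\bar\xi_i$. Normalize Busemann functions at $\bar p$ and put $\bar\Phi=\sum\la_ib_{\bar\xi_i}$. From $\Phi(q)\ge h(|o,q|)$ we obtain
\[\bar\Phi+\mu b_\eta\ge0 .\]
Along $\bar p\bar\xi$, the slope of $b_{\bar\xi_i}$ is at most $-\cos\eps_i$ and the slope of $b_\eta$ is at most $1$. So equality holds in all these bounds, and the rays $\bar p\eta$ and $\bar p\bar\xi$ form a line $c$.

Convexity of $\Phi$ on $op(t_n)$ shows that $\bar\Phi\le-\mu b_\eta$ on $\bar p\eta$. Hence $\bar\Phi$, and with it every $b_{\bar\xi_i}$, is affine on $c$. Thus $\bar\xi_i$ lies in the boundary of $P(c)=\R\times Y$, at distance $\eps_i$ from $\bar\xi$ in the direction of some $\om_i\in\geo Y$. As $|\bar\xi_i,\bar\xi_j|\le|\xi_i,\xi_j|$, we have $\angle(\om_i,\om_j)\le\theta_{ij}$. On $P(c)$, the function $\bar\Phi+\mu b_\eta$ equals $\sum m_ib_{\om_i}$. By $(*)$, the rays $\bar p\bar\xi$ and $\bar p\bar\xi_1$ bound a flat sector of angle $\eps_1$ inside a $3$-flat.

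Choose $R$ such that a Euclidean triangle with two sides of length $R$ enclosing the angle $\eps_1$ contains a disc of radius $R(D+2)$. Let $\Delta_t$ consist of $p(t)$ and the points at distance $R$ on the rays $p(t)\xi$ and $p(t)\xi_1$. By the above, for large $t$ we have $\Delta_t\subset N_{D+1}(F)$ for some $F\in\F$. By Lemma~\ref{lem_slab} and local finiteness, for large $t$ no other member contains $\Delta_t$ in its $(D+2)$-neighborhood. So $F$ is eventually independent of $t$, and $\xi\in\tits F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_C}(2)]
An interior point $\xi$ of a lune is the common midpoint of two short orthogonal segments of equal length. It is the barycenter of their four endpoints with equal weights. Lemma~\ref{lem_balance} gives $(*)$, so $\xi$ lies in a sphere. There are only countably many singular points, hence some interior point of the lune is a regular point of a sphere $\tits F$. The intersection of $\tits F$ with the open lune is then closed, has interior points, and has finite boundary. So it is everything.
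\end{proof}

\begin{lem}\label{lem_comp}
Let $c$ be a line with $P(c)=\R\times Y$. Every component of $\tits Y$ is either a single point, or the equator $\tits F\cap\tits Y$ of some $F\in\F$ with $F\subset P(c)$.
\end{lem}

\begin{proof}
A short segment in $\tits Y$ spans a lune in $\tits P(c)$, which lies in a sphere. Lunes over adjacent segments share an arc and so lie in the same sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_C}(3)]
Let $\xi_1,\xi_2,\xi_3$ span a triangle in the ball which is not a tripod. By the KKM lemma, some barycenter $\xi$ lies on none of the sides. Then all weights are positive and all $\theta_{ij}$ are less than $\pi$.

We check $(*)$. The points $\om_i$ are not all equal, because $\sum m_ib_{\om_i}$ is bounded below. By Lemma~\ref{lem_comp} they lie in the boundary of a flat in $Y$. On this flat $\sum m_ib_{\om_i}$ is affine, hence constant. So $\sum m_i\om_i=0$ as vectors. As no two of them are opposite, the $\om_i$ lie on a great circle and are pairwise independent. Lemma~\ref{lem_balance} applies. Hence $\xi$ lies in a sphere, a contradiction.
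\end{proof}

\section{Subgroups without free subgroups}\label{sec_walk}

In this section $G<\Ga$ is finitely generated and not amenable.

\subsection{Ping-pong and the hitting measure}
Two ideal points $y,z$ are {\em dual} if $g_no\to z$ and $g_n^{-1}o\to y$ for some sequence $g_n\in G$.

\begin{lem}\label{lem_walk}
There are a probability measure $\nu$ on $\geo X$ with $G$-invariant support $A$ and a number $\delta\in[\frac\pi2,\pi]$ such that the following hold.
\begin{enumerate}
\item Almost every pair in $A\times A$ is a pair of antipodes.
\item Any two points of $A$ are dual.
\item Every $G$-invariant Borel subset of $A\times A$ is null or conull.
\item For every $\eta\in\geo X$ we have $\angle(\eta,y)\ge\delta$ for almost all $y$.
\item The closed $G$-invariant set $M=\{\eta\mid\angle(\eta,y)\le\delta\text{ for all }y\in A\}$ is not empty.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w_n=g_1\cdots g_n$ be the simple random walk for a finite symmetric generating set. By Kesten's theorem \cite{Kes}, $\sup_g\mathbb P(w_n=g)$ decays exponentially. Since $\Ga$-orbits grow at most exponentially, the drift $l=\lim|o,w_no|/n$ is positive. By \cite[Theorem~2.1]{KM}, there is almost surely a ray $r$ from $o$ with $|w_no,r(ln)|/n\to0$. Let $\xi=r(\infty)$ and let $\nu$ be the law of $\xi$. It is stationary, so its support is $G$-invariant. Let $w_n'$, $r'$, $\xi'$ belong to an independent copy of the walk.

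(1) The element $w_n^{-1}w_n'$ has the law of $w_{2n}$. Hence $|r(t),r'(t)|/t\to2$ almost surely.

(2) Put $h_n=w_n(w_n')^{-1}$. The pair $(w_n,h_n)$ has the law of $(w_n,w_{2n})$. So $h_no\to\xi$ in probability, and likewise $h_n^{-1}o\to\xi'$. Thus almost all pairs are dual, and duality is a closed condition.

(3) Take a two-sided sequence of increments. The limits of $g_1\cdots g_no$ and of $g_0^{-1}\cdots g_{-n}^{-1}o$ are independent with law $\nu$. The shift moves this pair by $g_1^{-1}$. So an invariant set defines a shift-invariant event, cf.\ \cite{Kai}.

(4), (5) The function $\varphi(\eta)=-\int\cos\angle(\eta,y)\,d\nu(y)$ is lower semicontinuous. Write its minimum as $-\cos\delta$. For each $\eta$, the value $\varphi(w_n^{-1}\eta)$ is the conditional expectation of $-\cos\angle(\eta,\xi)$ given $g_1,\dots,g_n$. Martingale convergence yields (4). If $\eta$ minimizes $\varphi$, then $\angle(\eta,\cdot)=\delta$ almost everywhere, and $\eta\in M$ by semicontinuity. Finally, $\delta\ge\frac\pi2$ follows from (1) and (5).
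\end{proof}

\begin{prop}\label{prop_pp}
Suppose that $G$ has no non-abelian free subgroup. Let $0<s<\frac\pi2$, and let $N\subset\geo X$ be a closed $G$-invariant set which meets $\bar B_s(z)$ for all $z\in A$. Then for all $y,z\in A$ there is $\eta\in N$ with
\[|\eta,z|\le s\quad\text{and}\quad|\eta,y|\le\pi-s.\]
\end{prop}

\begin{proof}
The pairs $(y,z)$ for which there is no such $\eta$ form an open $G$-invariant subset of $A\times A$. If it is not empty, then it is conull. So it contains all pairs $(z_i,z_j)$, $i\ne j$, for suitable $z_1,\dots,z_4\in A$.

The compact non-empty set $N_i=N\cap\bar B_s(z_i)$ is disjoint from $\bar B_{\pi-s}(z_j)$ for $j\ne i$. In particular the $N_i$ are pairwise disjoint. Choose pairwise disjoint compact neighborhoods $U_i$ of $N_i$ in $N$ which still avoid these balls. By duality and Theorem~\ref{thm_pi}, there is $g\in G$ with
\[g(U_2\cup U_3\cup U_4)\subset U_2,\qquad g^{-1}(U_1\cup U_3\cup U_4)\subset U_1 .\]
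In the same way we find $h\in G$ for the pair $z_3,z_4$. By the ping-pong lemma, $g$ and $h$ generate a free group of rank two.
\end{proof}

\subsection{Almost every point is an antipode}

\begin{prop}\label{prop_delta}
If $G$ has no non-abelian free subgroup, then $\delta=\pi$.
\end{prop}

\begin{proof}
Suppose that $\rho=\pi-\delta>0$. By Lemma~\ref{lem_walk}(1), $\nu$ has no atoms. Since a point of a round sphere has only one antipode in it, all spheres are null sets. By Theorem~\ref{thm_C}(1) and Lemma~\ref{lem_walk}(4), almost every $y$ lies in no sphere and has distance at least $\delta$ from all singular points. Call such $y$ {\em typical}.

A geodesic can enter a sphere only at a singular point. So for typical $y$ the ball $B_\delta(y)$ meets no sphere. By Theorem~\ref{thm_C}(3), two geodesics starting at a point of $B_\delta(y)$ either share an initial segment or combine to a local geodesic.

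\smallskip
{\em Step 1: distinct points of $M$ have distance at least $2\rho$.}
Suppose $\eta,\eta'\in M$ and $0<|\eta,\eta'|<2\rho$. Let $y$ be typical and let $b$ be the last common point of $y\eta$ and $y\eta'$. Then $b\in B_\delta(y)$, so $\eta b\cup b\eta'$ is a local geodesic. It is part of a closed curve of length less than $2\pi$, and so contains no pair of antipodes. Hence it is the geodesic $\eta\eta'$. The midpoint of $\eta\eta'$ therefore has distance less than $\delta$ from all typical $y$. This contradicts Lemma~\ref{lem_walk}(4).

\smallskip
{\em Step 2.}
Fix a typical $y\in A$ with an antipode $z\in A$, and put $s=\rho/2$. Proposition~\ref{prop_pp} for $N=A$ shows that $|y,z|=\pi$, and provides $y'\in A$ with $|y,y'|=s$. Let $\eta\in M$ with $|\eta,y|>\delta-s$. Then $y\eta$ and $yy'$ share an initial segment, since otherwise $|\eta,y'|=|\eta,y|+s>\delta$. Two geodesics from $y$ to $z$ with a common initial segment coincide. Consequently, all $\eta\in M$ with $|\eta,y|>\delta-s$ and $|\eta,y|+|\eta,z|=\pi$ lie on one geodesic $\gamma$ from $y$ to $z$.

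\smallskip
{\em Step 3: the case $\delta=\frac\pi2$.}
By Step 2, $M$ consists of the midpoint of $\gamma$ alone, so $G$ fixes this point. The generators of $G$ have bounded displacement along a ray to it. Hence the centralizer of $G$ in $\Ga$ is infinite and contains an axial element $c$. The group $G$ preserves $\Min(c)=\R\times Y$ and acts on the first factor by translations. As the walk is symmetric, its drift in this factor vanishes. So $\nu$ is supported on $\geo Y$, and both ends of an axis of $c$ belong to $M$. This is a contradiction.

\smallskip
{\em Step 4: the case $\delta>\frac\pi2$.}
Choose $\eta_0\in M$ and $y_0\in A$ with $|\eta_0,y_0|=\delta$. By duality and Theorem~\ref{thm_pi}, $M$ meets $\bar B_\rho(z')$ for every $z'\in A$. Apply Proposition~\ref{prop_pp} to $N=M$ with the radii $\rho$ and $\rho+\eps$, where $\eps>0$ is small. By Step 2 we obtain two points of $M$ on $\gamma$ at distance $\eps$. This contradicts Step 1.
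\end{proof}

\section{Branching near a periodic line}\label{sec_axis}

In this section we prove the following key result.

\begin{prop}\label{prop_key}
Let $a\in\Ga$ have infinite order. There is no non-empty closed $a$-invariant set $A\subset\geo X$ with both of the following properties.
\begin{itemize}
\item[(A1)] For every finite subset of $\geo X$, its common antipodes in $A$ are dense in $A$.
\item[(A2)] For all $y,z\in A$ and $0<s<\frac\pi2$ there is $\eta\in A$ with $|\eta,z|\le s$ and $|\eta,y|\le\pi-s$.
\end{itemize}
\end{prop}

We assume that $A$ exists. Let $L:\R\to X$ be an axis of $a$, with ends $a^\pm=L(\pm\infty)$, and put $o=L(0)$. Busemann functions are normalized to vanish at $o$. Write $P=P(L)=\R\times Y$ and $L=\R\times\{u\}$.

The {\em meridian} of $\zeta\in\geo Y$ is the geodesic from $a^-$ to $a^+$ through $\zeta$. Its point at distance $\si$ from $a^-$ is denoted by $\zeta_\si$. We say that $\zeta$ is {\em isolated} if it is a component of $\tits Y$. By Lemma~\ref{lem_comp}, this happens if and only if its meridian lies in no sphere.

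\subsection{Finding an arc}
By (A2), $A$ has Tits diameter at most $\pi$. If $x\in A$ is an antipode of $a^\mp$, then $a^{\pm n}x\to a^\pm$ by Theorem~\ref{thm_pi}. Hence $a^\pm\in A$. By (A2) and Lemma~\ref{lem_sum}, there are points
\[\xi_n\in A\cap\geo P\quad\text{with}\quad|\xi_n,a^+|=\theta_n:=\tfrac1n .\]

Moreover, $A$ meets each sphere $\tits F$ in a finite set. Indeed, choose $x\in A$ antipodal to all singular points and to two further points of $\tits F$. Then $x\notin\tits F$, and all regular points of $\tits F$ have distance more than $\pi$ from $x$.

\begin{lem}\label{lem_arc}
There is an isolated $\zeta\in\geo Y$ with $\zeta_\si\in A$ for all $\si\in[0,\frac\pi2]$.
\end{lem}

\begin{proof}
Since $|a^-,\xi_n|<\pi$, the convex set $C_n=\{b_{a^-}+b_{\xi_n}\le-n\}$ is not empty. Its distance from $o$ is at least $n/2$. After passing to a subsequence, the nearest points to $o$ converge to an ideal point $\zeta$. As $a^-,\xi_n\in\geo C_n$, Lemma~\ref{lem_escape} gives $\angle(\zeta,a^\pm)\le\frac\pi2$. So $\zeta\in\geo Y$.

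Fix $0<\si<\frac\pi2$. By (A2) there are $\eta_n\in A$ with $|\eta_n,a^-|\le\si$ and $|\eta_n,\xi_n|\le\pi-\si$. They lie in $\geo C_n$ by Lemma~\ref{lem_sum}. An accumulation point has the form $\zeta'_\si\in A$, and $|\zeta',\zeta|\le\frac\pi2$ by Lemma~\ref{lem_escape}. If $\zeta$ were not isolated, then by Lemma~\ref{lem_comp} the points obtained for all $\si$ would lie in one sphere. This is impossible. So $\zeta$ is isolated and $\zeta'=\zeta$.
\end{proof}

\subsection{Regular points on an invariant half-plane}

\begin{lem}\label{lem_reg}
Let $\zeta\in\geo Y$ be isolated and fixed by $a$. Then the arc $\{\zeta_\si\mid0<\si<\si_0\}$ is open in $\tits X$ for some $\si_0>0$.
\end{lem}

\begin{proof}
The half-plane $H=\R\times u\zeta$ lies in $\Min(a)$. The centralizer $Z$ of $a$ acts cocompactly on $\Min(a)$, preserves $P$ and fixes $a^\pm$. A limit of lines whose ends tend to $a^\pm$ lies in $P$. So there is $\si_0\in(0,\frac\pi2)$ with the following property: every line which meets $\bar N_{W+2}(\Min(a))$, and whose ends are within Tits distance $\si_0$ of $a^-$ and $a^+$ respectively, meets $N_1(P)$.

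Suppose that the arc is not open. Then there is a Tits geodesic $\la\mapsto\eta_\la$ with $\eta_0=\zeta_\si$ for some $\si\in(0,\si_0)$ and $\eta_\la\notin\geo H$ for $\la>0$. Let $q_\la$ be the point of the ray $o\eta_\la$ at distance $W+2$ from $H$, and let $\bar q_\la$ be its projection to $H$. These points depend continuously on $\la>0$. As $\la\to0$, they converge to $\eta_0$ and $|\bar q_\la,L|\to\infty$.

Let $\la_n\to0$ and choose $z_n\in Z$ such that $z_n\bar q_{\la_n}$ is bounded. After passing to a subsequence, $z_nH$ converges to a flat $E=\R\times\ell\subset\Min(a)$. The images of the rays $o\eta_{\la_n}$ converge to a line $c$ through a point at distance $W+2$ from $E$. One half of $c$ lies in $\bar N_{W+2}(E)$. The other half is asymptotic to $\lim z_n\eta_{\la_n}=\lim z_n\eta_0\in\geo E$. Hence $c$ is parallel to a line in $E$ which makes the angle $\si$ with the $\R$-factor.

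The distance to $P$ is constant on $c$, and it is less than $1$ by the choice of $\si_0$. Projecting $c$ to $P$ and then to $Y$, we get a line parallel to $\ell$ at distance more than $W$. By Lemma~\ref{lem_slab}, $E$ lies in the closed $(D+W)$-neighborhood of a member of $\F$.

Fix $R>R(D+W+1)+|o,ao|$. We have shown that for small $\la$ the $R$-disc around $\bar q_\la$ in $H$ lies in $\bar N_{D+W+1}(F)$ for some $F\in\F$. By Lemma~\ref{lem_slab}(1), $F$ is independent of $\la$, and $aF=F$. So $\tits F$ contains $\eta_0$ and $a^\pm$, and hence the meridian of $\zeta$. But $\zeta$ is isolated.
\end{proof}

It follows that the point $\zeta$ of Lemma~\ref{lem_arc} is not fixed by $a$. Otherwise take $0<\si-\eps<\si+\eps<\si_0$ and a common antipode $x\in A$ of $\zeta_{\si\pm\eps}$. Every path from $\zeta_\si$ to $x$ passes through one of these two points, so $|\zeta_\si,x|>\pi$.

\subsection{Lines crossing the axis}
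We now have two distinct isolated points $\zeta$ and $a\zeta$ as in Lemma~\ref{lem_arc}. Let $\Pi:X\to Y$ be the nearest point projection to $P$, followed by the projection to $Y$. We say that points $q_n$ {\em approach $P$} if $|q_n,P|\to0$. If the endpoints of a segment are $\eps$-close to $P$, then so is the whole segment, and its image under $\Pi$ is $\eps$-close to a geodesic of constant speed. The {\em time} of a point $q$ is the number $t$ for which $L(t)$ is nearest to $q$.

Choose $T_n\ge n$ with $T_n(\cos\frac{\theta_n}2-\cos\theta_n)\ge n+1$. We have $b_{\xi_n}(L(t))=-t\cos\theta_n$. By (A1), there is an antipode $x_n\in A$ of $a^-$ so close to $\xi_n$ that
\[|b_{x_n}(L(t))+t\cos\theta_n|\le1\quad\text{for }0\le t\le3T_n .\]
For $0\le\si\le\theta_n/2$ put $f_{n,\si}=b_{x_n}+b_{\zeta_\si}$. Since $b_{\zeta_\si}(L(t))=t\cos\si$, convexity gives
\begin{align}
&f_{n,\si}(L(t))\ge n\quad\text{for }t\ge T_n,\label{eq_barrier}\\
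&\text{the slope of $b_{x_n}\circ L$ on $(-\infty,2T_n]$ tends to $-1$ uniformly as $n\to\infty$.}\label{eq_slope}
\end{align}
By \eqref{eq_barrier}, $x_n\ne a^+$. Also, points at bounded distance from $L$ at which $f_{n,\si}\le1$ have time less than $T_n$ for large $n$.

\begin{lem}\label{lem_attract}
Let $\si_n\in[0,\theta_n/2]$, $f_n=f_{n,\si_n}$ and $t_n\le T_n$. Let $q_n$ be at bounded distance from $L(t_n)$. Then $q_n$ approaches $P$ if and only if $\limsup\,(f_n(q_n)-f_n(L(t_n)))\le0$.
\end{lem}

\begin{proof}
Translate by powers of $a$ so that $L(t_n)$ stays bounded. The translates of $\zeta_{\si_n}$ converge to $a^-$. By \eqref{eq_slope}, those of $x_n$ converge to $a^+$. So the translates of $f_n-f_n(L(t_n))$ converge locally uniformly to $b_{a^-}+b_{a^+}$. This function vanishes on $P$ and is positive elsewhere.
\end{proof}

For $\tau\le0$, let $1/s$ be the parameter at which the ray from $L(\tau)$ to $x_n$ reaches distance $1$ from $L$. Since $a^jx_n\to a^+$ as $j\to\infty$, we can make $s$ arbitrarily small. Choose $\tau_n\le0$ such that the corresponding number $s_n$ satisfies $ns_n\le\theta_n/2$. Put $o_n=L(\tau_n)$.

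\begin{lem}\label{lem_slow}
After passing to a subsequence, there is $\kappa\in\geo Y$ with the following property. Suppose that $q_n$ is at bounded distance from $o_n$ and approaches $P$, and that $\Pi(q_n)\to v$. Let $r_n$ be the ray $q_nx_n$. Then, locally uniformly in $t$, the points $r_n(t/s_n)$ approach $P$, and $t\mapsto\Pi(r_n(t/s_n))$ converges to the unit speed ray $v\kappa$.
\end{lem}

\begin{proof}
The function $f_n=f_{n,0}$ is non-increasing along $r_n$ and non-decreasing along $L$. Let $e_n\in r_n$ be at bounded distance from $L$. By Lemma~\ref{lem_attract},
\[f_n(e_n)\le f_n(q_n)\le f_n(o_n)+o(1)\le o(1).\]
So the time of $e_n$ is less than $T_n$. As $b_{x_n}(e_n)\le b_{x_n}(q_n)$, \eqref{eq_slope} bounds this time from below by $\tau_n$ minus a constant. Thus $e_n$ is at bounded distance from $L(t_n)$ for some $t_n\in[\tau_n,T_n]$. Since $f_n(o_n)\le f_n(L(t_n))$, Lemma~\ref{lem_attract} shows that $e_n$ approaches $P$.

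First take $q_n=o_n$, and let $e_n$ be the point of $r_n$ at a fixed large distance from $L$. By the definition of $s_n$, the curves $\Pi(r_n(t/s_n))$ subconverge to a unit speed ray $u\kappa$. For general $q_n$, the rays stay at bounded distance from these. So every limit curve is a geodesic of constant speed which starts at $v$ and stays at bounded distance from $u\kappa$.
\end{proof}

Replacing $\zeta$ by $a\zeta$ if necessary, we may assume $\zeta\ne\kappa$. As $\zeta$ is isolated, the distance of $\zeta$ and $\kappa$ in $\tits Y$ is infinite.

\begin{lem}\label{lem_cross}
There is $R>0$ such that for all large $n$ there are $\si_n\in[0,\theta_n/2]$ and a line $c_n$ from $\zeta_{\si_n}$ to $x_n$ which meets $N_R(L)$.
\end{lem}

\begin{proof}
For $\om\in\geo Y$, let $V_\om$ be the compact set of points $v\in Y$ with $|u,v|=R$ for which the ray $v\om$ avoids $B_R(u)$. If $V_\zeta$ and $V_\kappa$ met for arbitrarily large $R$, then by Lemma~\ref{lem_escape} some point of $\tits Y$ would be within $\frac\pi2$ of both $\zeta$ and $\kappa$. So we can fix $R$ with $V_\zeta\cap V_\kappa=\emptyset$. Put
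\begin{align*}
C_n&=\bar N_R(L)\cap\{b_{x_n}\le b_{x_n}(o_n)\},\\
Q_n&=\{(\si,q)\in[0,ns_n]\times C_n\mid q\text{ minimizes }b_{\zeta_\si}\text{ on }C_n\}.
\end{align*}
By \eqref{eq_slope}, for large $n$, a point $q\in C_n$ with $b_{\zeta_\si}(q)\le b_{\zeta_\si}(o_n)$ has time in $[\tau_n-2R,\tau_n+2R]$. Hence $Q_n$ is compact. Its fibers over $[0,ns_n]$ are non-empty and convex, so $Q_n$ is connected. The minimizers are at bounded distance from $o_n$, and they approach $P$ by Lemma~\ref{lem_attract}.

If a minimizer lies in the open set $N_R(L)$, then by convexity it minimizes $b_{\zeta_\si}$ on the whole horoball. Lemma~\ref{lem_sum} then gives the required line. So suppose that, for infinitely many $n$, all minimizers have distance exactly $R$ from $L$.

Let $(\si_n,q_n)\in Q_n$, and let $r_n^-$ and $r_n^+$ be the rays from $q_n$ to $\zeta_{\si_n}$ and $x_n$. At the midpoint of $r_n^-(t)$ and $r_n^+(t)$, neither $b_{\zeta_{\si_n}}$ nor $b_{x_n}$ is larger than at $q_n$. This midpoint cannot lie in $N_R(L)$, as it would be a minimizer. Therefore
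\[|r_n^-(t),L|+|r_n^+(t),L|\ge2R\quad\text{for all }t\ge0 .\]
Put $m_n=\max(\si_n,s_n)$. Pass to a subsequence such that $\si_n/m_n\to\alpha$, $s_n/m_n\to\beta$ and $\Pi(q_n)\to v$. The ray $r_n^-$ is $|q_n,P|$-close to a ray in $P$ whose projection runs towards $\zeta$ with speed $\sin\si_n$. We evaluate the inequality at $t/m_n$ and use Lemma~\ref{lem_slow}. With $r_\zeta$ and $r_\kappa$ denoting the rays $v\zeta$ and $v\kappa$, we get $|u,v|=R$ and
\[|u,r_\zeta(\alpha t)|+|u,r_\kappa(\beta t)|\ge2R\quad\text{for all }t\ge0 .\]
If $\alpha=0$, then $v\in V_\kappa$. If $\beta=0$, then $v\in V_\zeta$. In any case $v\in V_\zeta\cup V_\kappa$, since otherwise the left hand side is less than $2R$ for small $t>0$.

Fix disjoint open neighborhoods of $V_\zeta$ and $V_\kappa$. For large $n$, the map $(\si,q)\mapsto\Pi(q)$ sends $Q_n$ into their union. It sends the fiber over $0$ into one of them and the fiber over $ns_n$ into the other. This contradicts the connectedness of $Q_n$.
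\end{proof}

\begin{lem}\label{lem_lines}
Let $c_n'$ be any lines from $\zeta_{\si_n}$ to $x_n$ such that $|c_n'(0),L|$ is bounded. Then $\si_n>0$ for large $n$, and $c_n'(t/\si_n)$ approaches $P$ for every $t\in\R$. The curves $t\mapsto\Pi(c_n'(t/\si_n))$ subconverge to a unit speed line $\ell'$ with $\ell'(-\infty)=\zeta$.
\end{lem}

\begin{proof}
Let $R'>\sup|c_n'(0),L|$, and let $e_n=c_n'(t_n)$, $t_n>0$, be the point at distance $R'$ from $L$. It minimizes $f_{n,\si_n}$. So it approaches $P$, by \eqref{eq_barrier} and Lemma~\ref{lem_attract}. Hence $c_n'((-\infty,t_n])$ is $o(1)$-close to a ray in $P$ whose projection runs towards $\zeta$ with speed $\sin\si_n$. In particular,
\[t_n\sin\si_n\ge R'-|c_n'(0),L|-o(1).\]
As $R'$ is arbitrary, all claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_key}]
Take the lines $c_n$ of Lemma~\ref{lem_cross}, with $c_n(0)\in N_R(L)$. Their ends lie in $A$, so $c_n$ bounds a flat half-plane $H_n$. Put $R'=R+W$.

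We claim that the convex set $H_n\cap\bar N_{R'}(L)$ is bounded for large $n$. Its points minimize $f_{n,\si_n}$, so their times are less than $T_n$. If it were unbounded, then $a^-$ would lie on the geodesic $\tits H_n$ from $\zeta_{\si_n}$ to $x_n$. This would give $|a^-,x_n|=\pi-\si_n<\pi$, whereas $x_n$ is an antipode of $a^-$.

Thus $H_n$ contains a line $c_n'$ parallel to $c_n$ whose distance from $L$ is exactly $R'$. Parametrize it so that $c_n'(0)$ is nearest to $L$. By Lemma~\ref{lem_lines}, the lines $c_n$ and $c_n'$ give rise to lines $\ell$ and $\ell'$ in $Y$ with
\[|u,\ell|\le R,\qquad|u,\ell'|=R',\qquad\ell(-\infty)=\zeta .\]

Inside $H_n$, the segment from $c_n(2t/\si_n)$ to $c_n'(0)$ and the segment from $c_n(0)$ to $c_n'(2t/\si_n)$ have the same midpoint. All four endpoints approach $P$. So $\ell(2t)\ell'(0)$ and $\ell(0)\ell'(2t)$ have the same midpoint too. By convexity, this midpoint is within $\frac12|\ell(0),\ell'(0)|$ of both $\ell(t)$ and $\ell'(t)$.

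Hence $\ell$ and $\ell'$ are parallel, at distance at least $W$. By Lemma~\ref{lem_slab}, the flat $\R\times\ell$ lies near a member of $\F$. Then the meridian of $\zeta$ lies in a sphere, although $\zeta$ is isolated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_B}]
Let $G<\Ga$ have no non-abelian free subgroup. It suffices to show that $G$ is amenable, so we may assume that it is finitely generated. Suppose that $G$ is not amenable, and let $A$ be as in Lemma~\ref{lem_walk}. Proposition~\ref{prop_delta} and Lemma~\ref{lem_walk}(4) give (A1), and Proposition~\ref{prop_pp} gives (A2). Since $G$ contains an element of infinite order, this contradicts Proposition~\ref{prop_key}.
\end{proof}

\section{Four-manifolds}\label{sec_four}

In this final section $X$ is the universal cover of $V$ and $\Ga=\pi_1(V)$. We cut $X$ along $3$-flats into products and pieces with isolated higher flats.

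Until the proof of Theorem~\ref{thm_A}, we assume that $X$ does not split off $\R^2$. By cocompactness, there is then a uniform bound on the radii of balls of $X$ contained in parallel sets of $2$-flats. In particular, parallel $3$-flats have distance at most some constant $D$.

\subsection{Parallel sets of 2-flats}
We call the parallel set $S=\R^2\times Y$ of a $2$-flat a {\em Seifert set} if $Y$ has at least three ideal points. Then $Y$ is a convex surface with boundary and of bounded inradius. By the KKM lemma, every triangle in $Y$ contains a point uniformly close to all three sides. So $Y$ is Gromov hyperbolic, and every $3$-flat in $S$ has the form $\R^2\times\ell$.

Seen from an interior point, $\geo Y$ is a closed subset of the circle of directions. It contains no arc, because the inradius is bounded. We call its complementary arcs {\em gaps}. There are at least three of them.

\begin{lem}\label{lem_seifert}
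The stabilizer of a Seifert set $S=\R^2\times Y$ is an extension of a hyperbolic group by a virtually abelian group. Moreover, $\geo Y$ has no isolated points.
\end{lem}

\begin{proof}
An isometry of $Y$ close to the identity preserves three given gaps, and so fixes three ideal points. It then fixes a point of $Y$ and the three rays from it, so it is the identity. Thus the isometry group of $Y$ is discrete.

The surface $Y$ is not flat, since otherwise it would contain a sector. Choose a ball $B_\eps(y)$ in its interior on which the curvature is negative. On $U=\R^2\times B_\eps(y)$, the first factor is tangent to the nullity space of the curvature tensor. Hence every $\gamma\in\Ga$ with $\gamma U\cap U\ne\emptyset$ preserves $S$ and its splitting.

By compactness of $V$, there is a finite subset of $\R^2\times\{y\}$ such that every point of this flat can be moved $\eps$-close to it by an element of $\Ga$. These elements preserve $S$ and move $y$ by at most $\eps$. So they induce only finitely many isometries of $Y$. Consequently, the kernel of the action of the stabilizer on $Y$ acts cocompactly on $\R^2$.

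The minimal set of the translation subgroup of this kernel is $S$. Hence the stabilizer acts cocompactly on $S$, and its quotient by the kernel acts geometrically on $Y$. The boundary of a non-elementary hyperbolic group is perfect.
\end{proof}

Every $3$-flat $F$ separates $X$ into two convex sides. We say that a Seifert set containing $F$ {\em extends} to a side if it contains a ray on that side whose endpoint is not in $\geo F$.

\begin{lem}\label{lem_side}
At most one Seifert set containing $F$ extends to a given side of $F$.
\end{lem}

\begin{proof}
Suppose there are two, $P(E)$ and $P(E')$, where $E,E'\subset F$ are not parallel. Let $q\in P(E)\cap P(E')$. The flat through $q$ parallel to $E$ has bounded distance from $P(E')$, hence lies in it. Its projection to the cross section of $P(E')$ is a line parallel to the projection of $F$. So $q\in P(F)$.

Now $P(F)$ is a slab of finite width. Let $F'$ be its boundary flat on the given side. Both parallel sets contain $F'$ and a point beyond it. By convexity, both contain a one-sided neighborhood of any given point of $F'$. So their intersection is not contained in $P(F)$, a contradiction.
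\end{proof}

\subsection{Cutting along 3-flats}
A $3$-flat is {\em crossed} if it meets another $3$-flat. The intersection is then transversal. It is a $2$-flat whose parallel set is a Seifert set extending to both sides. Being crossed is an open condition and depends only on the parallel class.

A flat $\R^2\times\ell$ in a Seifert set $S$ is uncrossed if and only if the ends of $\ell$ bound a gap. Indeed, if there are ideal points of $Y$ on both sides of $\ell$, then a line joining them crosses $\ell$. If $\ell$ spans a gap, then $S$ extends to exactly one side, and by Lemma~\ref{lem_side} no Seifert set extends to both.

Let $\mathcal E$ be the family of the middle flats of the slabs $P(F)$, where $F$ runs through the uncrossed $3$-flats. Its members are pairwise disjoint.

\begin{lem}
The family $\mathcal E$ is locally finite.
\end{lem}

\begin{proof}
Otherwise there are uncrossed flats $F_n\to F$ with $F_n$ not parallel to $F$. The convex set $F\cap\bar N_{D+1}(F_n)$ is a proper subset of $F$ and contains balls of radii tending to infinity. Slide these balls until they touch its boundary, and move the touching points into a compact set.

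In the limit we get uncrossed flats $F'$ and $F''$ such that the distance to $F''$ is at most $D+1$ on a half-space of $F'$, with equality at some point. They are not parallel, but they contain parallel $2$-flats. So they lie in a Seifert set, where they span two gaps with a common endpoint. This contradicts Lemma~\ref{lem_seifert}.
\end{proof}

We call the closures of the components of $X\setminus\bigcup\mathcal E$ the {\em pieces}. They are convex, and their stabilizers act geometrically on them.

\begin{prop}\label{prop_pieces}
Every piece $X'$ has isolated higher flats, or else its stabilizer preserves a Seifert set.
\end{prop}

\begin{proof}
Suppose first that $X'$ contains a flat $F$ crossed by $F'$. Then $F'\subset X'$ as well. Let $S=\R^2\times Y$ be the parallel set of $F\cap F'$, and let $p\in F\cap F'$. Every gap of $Y$ is spanned by a line $\ell$ with $\R^2\times\ell\in\mathcal E$.

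Consider a ray starting at $p$. If its component in $Y$ is trivial or points to an ideal point of $Y$, then the ray stays in $S$. Otherwise this component points into a gap, and the ray crosses the corresponding member of $\mathcal E$ before it can leave $S$. Hence $X'\subset S$. If $\gamma$ preserves $X'$, then $\gamma F$ and $\gamma F'$ lie in $S$. So $\gamma(F\cap F')$ is parallel to $F\cap F'$, and $\gamma S=S$.

Now suppose that $X'$ contains no crossed flat. Let $\F$ consist of the members of $\mathcal E$ which bound $X'$. Every $3$-flat in $X'$ is within distance $D$ of one of them. If two members of $\F$ contained parallel $2$-flats, they would span two gaps of a Seifert set. By Lemma~\ref{lem_seifert}, these gaps have four distinct endpoints. The two diagonals joining them give crossed $3$-flats with ideal boundaries in $\geo X'$. Then $X'$ contains flats parallel to these \cite[Sublemma~2.3]{Leeb}, a contradiction. So $X'$ has isolated higher flats.
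\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
Let $G<\Ga$ have no non-abelian free subgroup. Again it suffices to show that $G$ is amenable, and we may assume that $G$ is finitely generated. We will use that a subgroup of a hyperbolic group is virtually cyclic or contains a non-abelian free group.

If $X$ is flat, then $\Ga$ is virtually abelian. Suppose that $X=\R^2\times Y$ with $Y$ not flat. By Eberlein's theorem \cite{Eb}, the translations of the Euclidean factor in $\Ga$ form a normal subgroup $\Z^2$. The quotient acts geometrically on $Y$ and is hyperbolic. So $G$ is amenable.

In the remaining case, $G$ acts on the tree dual to $\mathcal E$, with virtually abelian edge stabilizers. Since $G$ has no non-abelian free subgroup, it preserves a vertex, an edge, an end or a pair of ends. In the last three cases $G$ is amenable. In the first case $G$ preserves a piece. It is then amenable by Proposition~\ref{prop_pieces}, together with Theorem~\ref{thm_B} and Lemma~\ref{lem_seifert}.
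\end{proof}

\begin{thebibliography}{HIJKW26}

\bibitem[AB98]{AB} S.~Adams and W.~Ballmann, {\em Amenable isometry groups of Hadamard spaces}, Math. Ann. 312 (1998), 183--195.

\bibitem[Bal95]{Bal} W.~Ballmann, {\em Lectures on spaces of nonpositive curvature}, DMV Seminar 25, Birkh\"auser, 1995.

\bibitem[BE87]{BE} W.~Ballmann and P.~Eberlein, {\em Fundamental groups of manifolds of nonpositive curvature}, J. Differential Geom. 25 (1987), 1--22.

\bibitem[Bes]{Bes} M.~Bestvina, {\em Questions in geometric group theory}, problem list.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Cap14]{Cap} P.-E.~Caprace, {\em Lectures on proper CAT(0) spaces and their isometry groups}, IAS/Park City Math. Ser. 21 (2014), 91--125.

\bibitem[Ebe83]{Eb} P.~Eberlein, {\em Euclidean de Rham factor of a lattice of nonpositive curvature}, J. Differential Geom. 18 (1983), 209--220.

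\bibitem[GS13]{GS} D.~Guralnik and E.~Swenson, {\em A `transversal' for minimal invariant sets in the boundary of a CAT(0) group}, Trans. Amer. Math. Soc. 365 (2013), 3069--3095.

\bibitem[Ham09]{Ham} U.~Hamenst\"adt, {\em Rank-one isometries of proper CAT(0)-spaces}, Contemp. Math. 501 (2009), 43--59.

\bibitem[HIJKW26]{HIJKW} J.~Hou, H.~Izeki, R.~Ji, A.~Karlsson and Y.~Wu, {\em Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

\bibitem[HK05]{HK} G.~C.~Hruska and B.~Kleiner, {\em Hadamard spaces with isolated flats}, Geom. Topol. 9 (2005), 1501--1538.

\bibitem[Kai03]{Kai} V.~Kaimanovich, {\em Double ergodicity of the Poisson boundary and applications to bounded cohomology}, Geom. Funct. Anal. 13 (2003), 852--861.

\bibitem[KM99]{KM} A.~Karlsson and G.~Margulis, {\em A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. 208 (1999), 107--123.

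\bibitem[Kes59]{Kes} H.~Kesten, {\em Full Banach mean values on countable groups}, Math. Scand. 7 (1959), 146--156.

\bibitem[Kle99]{Kl} B.~Kleiner, {\em The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999), 409--456.

\bibitem[Lee00]{Leeb} B.~Leeb, {\em A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften 326, 2000.

\bibitem[LS00]{LS} B.~Leeb and P.~Scott, {\em A geometric characteristic splitting in all dimensions}, Comment. Math. Helv. 75 (2000), 201--215.

\bibitem[OP22]{OP} D.~Osajda and P.~Przytycki, {\em Tits Alternative for 2-dimensional CAT(0) complexes}, Forum Math. Pi 10 (2022).

\bibitem[PS09]{PS} P.~Papasoglu and E.~Swenson, {\em Boundaries and JSJ decompositions of CAT(0)-groups}, Geom. Funct. Anal. 19 (2009), 559--590.

\bibitem[Ric18]{Ricks} R.~Ricks, {\em A rank rigidity result for CAT(0) spaces with one-dimensional Tits boundaries}, arXiv:1806.00147.

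\bibitem[Rua01]{Ru} K.~Ruane, {\em Dynamics of the action of a CAT(0) group on the boundary}, Geom. Dedicata 84 (2001), 81--99.

\bibitem[SW05]{SW} M.~Sageev and D.~Wise, {\em The Tits alternative for CAT(0) cubical complexes}, Bull. London Math. Soc. 37 (2005), 706--710.

\bibitem[Sch90]{Sch} V.~Schroeder, {\em Codimension one tori in manifolds of nonpositive curvature}, Geom. Dedicata 33 (1990), 251--263.

\bibitem[Sta22a]{St1} S.~Stadler, {\em CAT(0) spaces of higher rank I}, arXiv preprint, December 2022.

\bibitem[Sta22b]{St3} S.~Stadler, {\em Rank Rigidity for CAT(0) spaces without 3-flats}, arXiv:2212.07100.

\bibitem[Tit72]{Tits} J.~Tits, {\em Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.

\bibitem[Xie04]{Xie} X.~Xie, {\em Tits alternative for closed real analytic 4-manifolds of nonpositive curvature}, Topology Appl. 136 (2004), 87--121.

\end{thebibliography}

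\end{document}
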